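# Expanding polynomials and incidence bounds in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Elekes–Rónyai and Elekes–Szabó theorems over arbitrary fields and for sets of every size, with finite subfields as the only new obstruction. For example, a polynomial of bounded degree that is neither additive nor multiplicative takes $\gtrsim N^{6/5}$ values on any $N\times N$ grid, unless the grid correlates with a finite subfield. The main tool is an inverse theorem for point–curve incidences. If $N$ points and $N$ curves from a two-parameter family have more than $CN^{7/5}$ incidences, then the points concentrate, along some of the curves, on sublines over a finite subfield of about the size of the number of points per curve or larger. The threshold $7/5$ is best possible.

## 1. Introduction

Throughout, $K$ is an arbitrary field, $k$ is its algebraic closure, and $p$ is its characteristic. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the degree and dimension parameters, never on $K$ or $p$.

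Call $f\in K[x,y]$ *special* if $f=Q(F(x)+G(y))$ or $f=Q(F(x)G(y))$ for univariate polynomials $Q,F,G$ over $k$. Elekes and Rónyai [ER] proved that non-special real polynomials expand finite sets. Elekes and Szabó [ES] extended this to algebraic relations over $\mathbb C$. Both results rest on Szemerédi–Trotter bounds for curves.

These statements fail in positive characteristic, because a finite subfield is closed under every polynomial defined over it. Hrushovski [H] conjectured that large finite subfields are the only cause of such failures; see also the introduction of [BM]. We prove this for plane curves, for polynomial expansion, and for ternary relations between subsets of $K$.

### 1.1. Previous results

* **Large sets.** Following Bukh and Tsimerman [BT], Tao [T] proved that a non-special $f$ satisfies $|f(A,B)|\gtrsim |K|$ if $K$ is finite of large characteristic and $|A||B|\ge C|K|^{15/8}$.
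* **Large characteristic.** Lewko [L] proved the bound $I\lesssim (mn)^{2/3}+m+n+mn/p$ for $m$ points and $n$ lines. Miao and Xie [MX] obtained a similar estimate independently, and Le Quang-Ham [LQ] extended it to two-parameter families of curves. This is sharp over prime fields. For $m=n=N\ge p^2$, it does not improve the trivial bound $N^{3/2}$.
* **Lines over general finite fields.** The sum-product method of [BKT] gives small savings under subfield-avoidance hypotheses. Jones [J] obtained $N^{3/2-1/12838}$, and Mohammadi [M] treated Cartesian products. The best sum-product exponent I know in this generality is $12/11-o(1)$ [LR].
* **Valued fields.** Bays and Martin [BM] proved power savings and an Elekes–Szabó theorem for fields with a valuation whose residue field is finite. Tartarotti [Ta] made the exponents uniform and obtained $N^{13/9}$ for lines. The constants depend on the order of the residue field.

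None of these results shows that a general polynomial expands subsets of $\mathbb F_{2^\ell}$ with $\ell$ prime.

### 1.2. Expansion

A *copy of $\mathbb F_q$ of degree at most $C$* is a set
$$\{x\in k:\ \Phi(x,\theta)=0\text{ for some }\theta\in\mathbb F_q\},$$
where $\Phi$ is an irreducible polynomial over $k$ of degree at most $C$ that involves both variables. It has at most $Cq$ elements.

**Theorem 1 (Elekes–Rónyai over all fields).** *For every $d$ there is $C$ with the following property. Let $f\in K[x,y]$ be non-special of degree at most $d$. Let $A,B\subset K$ be finite with $1\le |A|\le|B|\le|A|^2$, and put $S=|f(A,B)|$. Then at least one of the following holds.*

1. *$S\ge C^{-1}|A|^{2/5}|B|^{4/5}$.*
2. *There is a finite subfield $\mathbb F_q\subseteq K$ with $q\le CS$ such that at least $|A|^2/(CS)$ elements of $A$ lie in a copy of $\mathbb F_q$ of degree at most $C$.*

Copies are needed in place of subfields: take $f=g(\alpha(x),y)$ with $g$ defined over $\mathbb F_q$, $A=\alpha^{-1}(\mathbb F_q)$ and $B=\mathbb F_q$.

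**Corollary 2.** *Let $f\in K[x,y]$ be non-special of degree at most $d$.*

*(a) If all proper finite subfields of $K$ have at most $q_*$ elements, where $q_*\ge1$, and $|A|=|B|=N$, then*
$$|f(A,B)|\gtrsim\min(N^{6/5},\,N^2/q_*,\,|K|).$$
*In $\mathbb F_{2^\ell}$ with $\ell$ prime, this reads $|f(A,B)|\gtrsim\min(N^{6/5},2^\ell)$.*

*(b) If $K$ is any finite field, then $|f(A,B)|\gtrsim|K|$ whenever $|A|,|B|\ge|K|^{5/6}$ or $|A||B|\ge|K|^{7/4}$.*

Part (b) contains Tao's theorem and removes its hypothesis on the characteristic.

Now let $F\in k[x,y,z]$ be irreducible and involve all three variables. Call $F$ *group-like* if the following holds over some algebraically closed extension of $k$. There is a connected one-dimensional algebraic group $G$ such that the coordinates of a generic zero of $F$ are interalgebraic with elements $g$, $h$, $g+h$ of $G$, respectively.

**Theorem 3 (Elekes–Szabó over all fields).** *For every $d$ there is $C$ with the following property. Let $F$ be as above, of degree at most $d$ and not group-like. Let $A_1,A_2,A_3\subset K$ have $N$ elements each. Suppose that $F$ has at least $N^2/\lambda$ zeros in $A_1\times A_2\times A_3$, where $1\le\lambda\le N^{1/10}/C$.*

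*Then there is a finite subfield $\mathbb F_q\subseteq K$ with $q\le C\lambda^2N$ such that at least $N/(C\lambda^2)$ elements of $A_1$ lie in a copy of $\mathbb F_q$ of degree at most $C$.*

### 1.3. Incidences

A *$\nu$-parameter family of complexity $d$* is a set of irreducible curves in $k^2$ of degree at most $d$ satisfying the following condition. For each $e\le d$, the equations of the members of degree $e$ lie in a closed subset of $\mathbb P(k[X_1,X_2]_{\le e})$ of dimension at most $\nu$ and total degree at most $d$.

An *$\mathbb F_q$-subline* of an irreducible curve $\gamma$ is a set
$$\{x\in\gamma:\ [\alpha(x):\beta(x)]\in\mathbb P^1(\mathbb F_q)\},$$
where $\alpha,\beta$ are polynomials of degree at most $\deg\gamma$ and $\alpha/\beta$ is nonconstant on $\gamma$. For a line this is the usual notion.

**Theorem 4 (inverse theorem).** *For all $d$ and $\nu\ge2$ there is $C$ with the following property. Let $P\subset K^2$ have $m$ points and let $\mu\ge C$. Let $\mathcal C$ be a $\nu$-parameter family of complexity $d$, each member of which contains at least $\mu$ points of $P$. Then all but*
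$$C\left(\frac{m^\nu}{\mu^{\nu+1/2}}+\frac m\mu\right)$$
*members $\gamma$ satisfy:*

$(*)$ *there is a finite subfield $\mathbb F_q\subseteq K$ with $\mu/C\le q\le Cm/\mu$ such that at least $\mu/2$ points of $P$ lie on an $\mathbb F_q$-subline of $\gamma$.*

In particular, a family with $\nu\ge2$ parameters can have $N^{\nu-o(1)}$ members that each contain $N^{1-o(1)}$ points of an $N\times N$ grid only if $K$ has a subfield of order $N^{1+o(1)}$. This is a finitary form of the clause "non-modularity yields a field" in Zilber's trichotomy.

**Theorem 5.** *Let $I$ be the number of incidences between at most $m$ points of $K^2$ and at most $n$ curves from a two-parameter family of complexity $d$. Suppose that $I\ge C(m^{4/5}n^{3/5}+m+n)$, where $C=C(d)$. Then there is a finite subfield $\mathbb F_q\subseteq K$ with $I/n\lesssim q\lesssim mn/I$, and one of the curves has at least $I/(4n)$ of the points on an $\mathbb F_q$-subline. Hence, in all cases,*
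$$I\lesssim m^{4/5}n^{3/5}+m+n+\max_{\mathbb F_q\subseteq K}\min\left(qn,\frac{mn}q\right),$$
*where the last term is omitted in characteristic zero.*

**Sharpness.** Let $K=\mathbb F_q(\theta)$, and let $S_j$ be the set of polynomials in $\theta$ of degree less than $j$. Take $P=S_2\times S_{b+1}$ and the lines with slope in $S_b$ and intercept in $S_{b+1}$. Then
$$m=q^{b+3},\qquad \mu=q^2,\qquad n=q^{2b+1}=m^2\mu^{-5/2},$$
while the largest finite subfield has only $\sqrt\mu$ elements. So for $\nu=2$ the exponent $5/2$ in Theorem 4 cannot be increased. For $b=2$ we get $m=n=N$ and $I=N^{7/5}$, while the last term in Theorem 5 is only $N^{6/5}$.

**Corollary 6.** *There is an absolute constant $c>0$ with the following property. If $A\subset K$ has $N$ elements and $S=|A+A||AA|\le cN^{7/3}$, then $\gtrsim N^3/S$ elements of $A$ lie in a Möbius image of a subfield of order $\lesssim S/N$.*

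This gives the sum-product exponent $7/6$ for sets that avoid Möbius images of subfields.

**Scope.** Over prime fields and in characteristic zero, the bounds of [L, LQ] are stronger than Theorem 5. The content here concerns configurations that are large compared with the characteristic. I do not claim that the exponents in Theorems 1 and 3 are optimal, and I do not treat Hrushovski's conjecture for relations between higher-dimensional varieties.

**Method.** The model case is $P=\mathbb F_q^2$ with the lines $w=ts+u$. The polynomial $u^q-u+s(t^q-t)$ vanishes whenever the line $(t,u)$ passes through a point $(s,w)\in P$. Wherever it vanishes, the point also lies on a second line, the Frobenius twist $(t^q,u^q)$. We recover this picture from the incidence count alone.

The interpolation in Step 1 is a dual form of Lewko's. Where his argument stops because a derivative vanishes identically, we extract a Frobenius power, in the spirit of the Rédei-type theorem of [BBBSS]. The Wronskians follow Stöhr and Voloch [SV].

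## 2. Tools

We use Bézout's theorem freely. We also use that boundedly many constructible operations on varieties of bounded degree give sets of bounded degree, uniformly in $k$.

**Hasse derivatives.** Let $L/k$ be a function field with separating transcendence basis $(z_i)$. The substitution $z_i\mapsto z_i+\xi_i$ extends uniquely to a homomorphism $g\mapsto\sum_\alpha\partial^{(\alpha)}g\,\xi^\alpha$ from $L$ to $L[[\xi]]$ with $\partial^{(0)}g=g$.

Suppose that $\partial^{(\alpha)}g=0$ for $0<|\alpha|\le T$, where $T\ge1$. If $p=0$, then $g\in k$. If $p>0$, then $g\in L^q$, where $q$ is the least power of $p$ exceeding $T$. This follows from $\partial_i^{(p^j)}(h^{p^j})=(\partial_ih)^{p^j}$. Conversely, $\partial^{(\alpha)}$ kills $L^q$ when $0<|\alpha|<q$.

**A genus bound.** Let $\Gamma$ be a curve with geometric genus $g$. Let $L_0\subset\dots\subset L_j=k(\Gamma)$, where $L_0$ is a rational function field and $L_i=L_{i-1}(z_i)$. Then
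$$g\le\sum_i[L_i:L_{i-1}]\deg_\Gamma z_i.\tag{2.1}$$
Indeed, Castelnuovo's inequality [St, Theorem 3.11.3] gives
$$g(L_i)\le[L_i:L_{i-1}]\big(g(L_{i-1})+[L_i:k(z_i)]\big).$$
Multiply by $[k(\Gamma):L_i]$ and sum.

**An intersection inequality.** If $\mathsf A,\mathsf B,\mathsf R$ are nef classes on a smooth projective surface and $\mathsf B^2>0$, then
$$(\mathsf B^2)(\mathsf A\cdot\mathsf R)\le2(\mathsf A\cdot\mathsf B)(\mathsf R\cdot\mathsf B).\tag{2.2}$$
To see this, write $\mathsf A=a\mathsf B+\mathsf A'$ and $\mathsf R=b\mathsf B+\mathsf R'$ with $\mathsf A',\mathsf R'$ orthogonal to $\mathsf B$. Then $-\mathsf A'^2\le a^2\mathsf B^2$ and $-\mathsf R'^2\le b^2\mathsf B^2$. The Hodge index theorem and Cauchy–Schwarz give $\mathsf A'\cdot\mathsf R'\le ab\,\mathsf B^2$.

**Lemma 7.** *Let $G$ be a system of $\kappa$ polynomials of degree at most $h$ in $\kappa$ variables $z$, with Jacobian determinant $\Theta$. There are vectors $p_\alpha$ of polynomials of degree at most $2\kappa h|\alpha|$ such that*
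$$G\Big(z+\sum_{\alpha\ne0}p_\alpha(z)\xi^\alpha\Big)=G(z)+\Theta(z)^2\xi .$$

*Proof.* Expand $G(z+\zeta)=G(z)+G'\zeta+\sum_{|\beta|\ge2}G_\beta\zeta^\beta$ and put $\zeta=\Theta\zeta_1$. It suffices to solve
$$\zeta_1=\operatorname{adj}(G')\Big(\xi-\sum_{|\beta|\ge2}\Theta^{|\beta|-2}G_\beta\zeta_1^\beta\Big).$$
This determines the coefficients of $\zeta_1$ recursively. By induction, the coefficient of $\xi^\alpha$ has degree at most $(2|\alpha|-1)\kappa h$. ∎

**Lemma 8.** *Let $|P|=m$, and consider irreducible curves of degree at most $d$.*

*(a) The curves containing at least $2d\sqrt m$ points of $P$ have at most $2m$ incidences with $P$ in total.*

*(b) Let $\bar Y$ be an irreducible variety of equations containing $n\ge2$ such curves, each with at least $\mu\ge2d^2$ points of $P$. Then some proper hyperplane section of $\bar Y$ contains at least $n\mu/(2m)$ of them.*

*Proof.* (a) Take $j\le1+2\sqrt m/d$ such curves, containing $\mu_1,\dots,\mu_j$ points. Then $m\ge\sum\mu_i-d^2\binom j2\ge\frac12\sum\mu_i$, which forces $j\le\sqrt m/d$. So there are at most $\sqrt m/d$ such curves, and the inequality applies to all of them together.

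(b) At most $d^2$ points lie on every curve of $\bar Y$. Every other point defines a proper hyperplane section. Average over these points. ∎

## 3. Proof of Theorem 4

### Step 0. Reductions and coordinates

By Lemma 8(a) we may assume $m\ge\mu^2/(4d^2)$. Then $m/\mu\lesssim m^2\mu^{-5/2}$. We must show that a family in which no member satisfies $(*)$ has $\lesssim(m/\mu)^\nu\mu^{-1/2}$ members.

By Lemma 8(b) and induction, it suffices to treat $\nu=2$. The same lemma shows that a curve of bounded degree in the space of equations contains $O(m/\mu)$ members, so we may discard these whenever convenient.

Write $x=(s,w)$ for a point of the plane, and identify curves with their equations. After splitting the family into boundedly many parts and possibly swapping $s$ and $w$, we may assume the following. All members $\gamma$ have the same degree $e$, satisfy $\partial_w\gamma\ne0$, and lie on one irreducible surface $\bar Y\subset\mathbb P(V)$. Here $V$ is the space of polynomials of degree at most $e$. Put $M=\dim V$.

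Each member has more than $d^2$ points in $K^2$, so it is invariant under $\operatorname{Aut}(k/K)$. If $\bar Y$ has a conjugate $\bar Y^\sigma\neq\bar Y$, then all members lie in $\bar Y\cap\bar Y^\sigma$ and we are done. So assume that $\bar Y$ is invariant.

Choose a linear form $\ell$ on $V$ that vanishes at no member, and let $Y\subset V$ be the affine chart $\ell=1$ of $\bar Y$. Choose polynomials $F=(F_1,\dots,F_{M-2})$ of bounded degree vanishing on $Y$, and linear forms $t,u$, such that the Jacobian determinant $\Delta_0$ of $(F,t,u)$ is not identically zero on $Y$. Discard the members at which $\Delta_0=0$.

At each remaining member, $Y$ is smooth, is locally defined by $F=0$, and has étale coordinates $t,u$. A nonzero tangent vector $\alpha\in T_\gamma Y\subset V$ has $\ell(\alpha)=0$, so it is not a multiple of $\gamma$. Therefore
$$\text{every nonzero }\alpha\in T_\gamma Y\text{ has at most }e^2\text{ zeros on }\gamma.\tag{3.1}$$

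For $y\in V$, let $y(x)$ be its value at $x$. Let $\Delta(x,y)$ be the Jacobian determinant of $(F,y(x),t)$ with respect to $y$. Define
$$E=\{(x,y)\in k^2\times Y:\ y(x)=0,\ \ \Delta_0\,\Delta\,\partial_wy(x)\ne0\}.$$
This is a smooth threefold on which both $(s,w,t)$ and $(s,t,u)$ are étale coordinates.

Let $E_\gamma$ be the fibre of $E$ over a member $\gamma$, and put $P_\gamma=\{x\in P:(x,\gamma)\in E\}$. We have $\Delta(x,\gamma)=\pm\Delta_0(\gamma)\beta(x)$, where $\beta\in T_\gamma Y$ satisfies $t(\beta)=0$ and $u(\beta)=1$. By (3.1), $E_\gamma$ omits only $O(1)$ points of $\gamma$. Thus $|P_\gamma|\ge3\mu/4$.

We will choose constants $c_1,C_1,c_2,c_3$, in this order, depending only on $d$. We then take $\eta>0$ sufficiently small, and $\mu$ large in terms of $\eta$. **Implied constants in the rest of this section do not depend on $\eta$.** Put
$$r=\lfloor\eta\sqrt\mu\rfloor,\quad D=\lceil C_1m/\mu\rceil,\quad n=\lfloor c_1D^2/r\rfloor,\quad J=\lfloor c_2\mu\rfloor,\quad T=\lfloor c_3\mu/r\rfloor .$$
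Then $D\gtrsim\mu$, $T\gtrsim r/\eta^2$, and $n\asymp\eta^{-1}m^2\mu^{-5/2}$. It suffices to show that among any $n$ members, one satisfies $(*)$. Fix $n$ members.

### Step 1. Interpolation

Apply Lemma 7 to $(F,y(x),s,w,t)$, with a single variable $\xi$ in the slot of $t$ and zero in the other slots. For a polynomial $Q$, let $Q_j$ be the coefficient of $\xi^j$ after the resulting substitution. On $E$ we have $Q_j=\Delta^{2j}\partial_t^{(j)}Q$ in the coordinates $(s,w,t)$. So the $Q_j$ measure the order of vanishing of $Q$ along the fibres of $E\to k^2$.

Consider polynomials $Q(s,t,u)$ of degree at most $r$ in $s$ and at most $D$ in $(t,u)$. They form a space of dimension at least $rD^2/2$. For such $Q$, the polynomial $Q_j$ has degree at most $r+O(j)$ in $x$.

Requiring $Q_j(\cdot,\gamma)$ to vanish on $\gamma$, for all members $\gamma$ and all $j<r$, therefore imposes $O(nr^2)$ linear conditions. If $c_1$ is small, there is a nonzero solution $Q$.

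The fibre of $E$ over a point $x\in P$ is a smooth curve of bounded degree. On it, $Q$ has degree at most $D$ and vanishes to order at least $r$ at each point $(x,\gamma)$. Call a pair $(x,\gamma)$ with $x\in P_\gamma$ *good* if $Q$ vanishes identically on the component of this fibre through $(x,\gamma)$.

By Bézout's theorem, $O(mD/r)$ pairs are not good. This is at most $n\mu/8$ if $C_1$ is large. Hence at least $n/2$ members belong to at least $\mu/2$ good pairs each. Keep only these members.

Replace $Q$ by its squarefree part. This preserves the degree bounds and the vanishing on the fibre components through good pairs. So every $Q_j$ vanishes at every good pair. If $c_2$ is small, Bézout's theorem now shows that $Q_j(\cdot,\gamma)$ vanishes on all of $\gamma$ for every $j<J$.

Let $g_\gamma$ be the function $(x,y)\mapsto\gamma(x)$, and let $\mathcal O_\gamma$ be the local ring of $E$ at the generic point of $E_\gamma$. Near $E_\gamma$, the surface $g_\gamma=0$ has étale coordinates $(s,t)$, and $E_\gamma$ is given by $t=t(\gamma)$. We have shown that $Q$ vanishes to order at least $J$ along $E_\gamma$ on this surface. That is,
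$$\operatorname{length}\mathcal O_\gamma/(Q,g_\gamma)\ge J.\tag{3.2}$$

### Step 2. A component on which the Wronskians vanish

The surface $Z=\{Q=0\}\subset E$ is reduced, because $Q$ is squarefree and $(s,t,u)$ are étale coordinates.

For each irreducible component $W$, let $\widetilde W$ be a resolution of the normalization of its closure in $\mathbb P^2\times\mathbb P(V)$. Let $\mathsf A$ and $\mathsf B$ be the pullbacks of the two hyperplane classes, and put $\delta_W=(\mathsf A+\mathsf B)^2$. By Bézout's theorem,
$$\sum_W\delta_W\lesssim D.$$

A *branch* of $W$ over $\gamma$ is a prime divisor $v$ of the normalization of $W$ lying over $E_\gamma$. We also write $v$ for its valuation, and put $f_v=[k(v):k(E_\gamma)]$. As $\mathsf A$ is nef and $\mathsf A\cdot v\ge f_v$, every effective divisor $\mathsf G$ on $\widetilde W$ satisfies
$$\sum_vf_v\operatorname{ord}_v\mathsf G\le\mathsf A\cdot\mathsf G,\tag{3.3}$$
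where the sum is over all branches of $W$ over all members. In particular, $\sum_vf_v\,v(h)\le\delta_W\deg h$ for any polynomial $h(x,y)$ that is nonzero on $W$.

For each $W$, choose $z_1,z_2\in\{s,w,t\}$ such that the Jacobian determinant $\Theta$ of $(F,y(x),Q,z_1,z_2)$ is nonzero on $W$. This is possible because $Z$ is generically smooth. We have $\deg\Theta\lesssim D$.

If a branch $v$ over $\gamma$ has $v(\Theta)=0$, then $Z$ is smooth at the generic point of $E_\gamma$. In that case $v$ is the only branch of any component over $\gamma$, and $f_v=1$.

We discard two kinds of members.

* Discard $\gamma$ if $E_\gamma$ lies in a component that does not dominate the $x$-plane. Each such component contains at most one $E_\gamma$, so this removes $O(D)\lesssim\eta n$ members.
* Discard $\gamma$ if it has a branch with $f_v>r/\eta$. Such a branch has $v(\Theta)\ge1$, so by (3.3) this removes $O(\eta D^2/r)\lesssim\eta n$ members.

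At least $n/4$ members remain. For each of them, (3.2) and the formula for orders of vanishing under normalization [F, Example 1.2.3] give
$$\sum_{v\text{ over }\gamma}f_v\,v(g_\gamma)\ge J,\tag{3.4}$$
where the sum includes the branches of all components.

Fix a component $W$ and put $L=k(W)$. Let $\phi\in L^M$ be the vector of monomials in $x$ of degree at most $e$. Let $U_j\subset L^M$ be the span of the vectors $\partial^{(\alpha)}\phi$ with $|\alpha|\le j$, the derivatives being taken with respect to $z_1,z_2$. Call $W$ *classical* if $U_T=L^M$.

Suppose that $W$ is classical. Consider the homomorphism
$$\tau:L\to L[[\xi_1,\xi_2]],\qquad\tau(g)=\sum_\alpha\Theta^{2|\alpha|}\,\partial^{(\alpha)}g\;\xi^\alpha .$$
By Lemma 7 and uniqueness in Hensel's lemma, the coefficient of $\xi^\alpha$ in the image of a coordinate function is a polynomial of degree $O(D|\alpha|)$ when $\alpha\neq0$. So there are $\alpha_1,\dots,\alpha_M$ with $|\alpha_i|\le T$ such that
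$$\omega=\det\big([\xi^{\alpha_i}]\,\tau(\phi_j)\big)_{i,j}$$
is a polynomial of degree $O(TD)$ that is nonzero on $W$.

Let $v$ be a branch of $W$ over a remaining member $\gamma$, with valuation ring $\mathcal O_v$. Then $\tau(\mathcal O_v)\subset\mathcal O_v[[\xi]]$, by an argument of Seidenberg [Se]. Indeed, $\tau$ maps polynomial functions into $\mathcal O_v[[\xi]]$. This ring is regular, hence integrally closed, so $\tau$ also maps into it every element of $L$ that is integral over the polynomial functions. Localizing gives the inclusion.

If $\pi$ is a uniformizer, then $\tau(\pi)\equiv\pi \pmod{(\xi_1,\xi_2)}$. Hence $v([\xi^\alpha]\tau(g))\ge v(g)-|\alpha|$ for $g\in\mathcal O_v$. Replacing the monomials by a basis of $V$ containing $\gamma$ changes $\omega$ by a constant factor, so
$$v(\omega)\ge\max(0,\,v(g_\gamma)-T).$$
It follows that $v(\Theta^T\omega)\ge v(g_\gamma)/2$. This is clear if $v(\Theta)\ge1$. If $v(\Theta)=0$, it holds because $v$ is then the only branch and $v(g_\gamma)\ge J\ge2T$.

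Apply (3.3) to $\Theta^T\omega$ on every classical component, and compare with (3.4). The number of remaining members whose branches all lie on classical components is $O(TD^2/J)$. This is at most $n/8$ if $c_3$ is small.

So there is a non-classical component $W$ dominating the $x$-plane, and a set $\mathcal C_1$ of remaining members with branches on $W$, such that
$$|\mathcal C_1|\gtrsim n\delta/D\asymp\delta D/r,\qquad\text{where }\delta=\delta_W\lesssim D.\tag{3.5}$$
Fix this $W$ and one branch $v_\gamma$ on it for each $\gamma\in\mathcal C_1$.

### Step 3. A second curve through $x$

Put $T'=\lfloor T/M\rfloor$. The spaces $U_0\subset U_{T'}\subset\dots\subset U_{MT'}$ are all proper, so two consecutive ones equal some space $U$. Then $U$ is stable under $\partial^{(\alpha)}$ for $|\alpha|\le T'$.

The reduced echelon basis of $U$ is killed by these operators when $\alpha\ne0$, because its derivatives lie in $U$ and have zero pivot entries. So $U$ is annihilated by a nonzero vector whose entries are killed by the same operators. View this vector as a polynomial $y'\in V\otimes L$. Since $\phi\in U$,
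$$y'(x)=0.$$

As $W$ dominates the $x$-plane, $y'$ is not proportional to a polynomial over $k$. Hence $p>0$, and the coefficients of $y'$ lie in $L^{q_0}$ for a power $q_0$ of $p$ with
$$q_0>T'\gtrsim r/\eta^2.\tag{3.6}$$

**Claim.** *Let $v$ be a prime divisor of $\widetilde W$ that $x$ maps, with degree $f<q_0/e^2$, onto an irreducible curve $\gamma$ of degree $e$. Then $[y']=[\gamma]$ on $v$.*

*Proof.* Divide $y'$ by a coefficient of least valuation and restrict to $v$. We get a nonzero polynomial $\bar y$ with coefficients in $k(v)^{q_0}$ such that $\bar y(x)=0$. Let $\bar y_z\in V$ be its value at a general point $z$ of $v$.

The coefficients of $\bar y-\bar y_z$ vanish to order at least $q_0$ at $z$. So the function $\bar y_z(x)$ on $v$ does too. This function has degree at most $e^2f<q_0$, so it is zero. Thus $\bar y_z$ is a multiple of $\gamma$. ∎

The claim applies to every $v_\gamma$, because $f_{v_\gamma}\le r/\eta$. We may therefore normalize $\ell(y')=1$. The coefficients still lie in $L^{q_0}$, and
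$$y'=y=\gamma\quad\text{on }v_\gamma\qquad(\gamma\in\mathcal C_1).\tag{3.7}$$
Being irreducible of degree $e$ is an open condition, so $y$ and $y'$ have this property at a general point of $W$.

Both $(ds,dt,du)$ and $(ds,dw,dt)$ span the two-dimensional space $\Omega_{L/k}$. So $dy\ne0$ and $dx\ne0$. Since $dy'=0$, we have $y'\ne y$.

The map $W\to Y$ is dominant. Otherwise its image would be a curve, and its general fibre would be a prime divisor to which the claim applies with $f=1$. This would give $y'=y$.

Thus $t,u$ are algebraically independent in $L$. The equations $Q(s,t,u)=0$ and $y(s,w)=0$ then give $[L:k(y)]\le er$. Therefore
$$1\le\mathsf B^2\lesssim r.\tag{3.8}$$

### Step 4. The second curve moves with low degree

Blow up $\widetilde W$ so that $[y']$ becomes a morphism to $\mathbb P(V)$. Let $\mathsf R$ be the pullback of the hyperplane class. We prove
$$\mathsf R\cdot\mathsf B\lesssim\delta,\qquad(\mathsf B^2)(\mathsf A\cdot\mathsf R)\lesssim\delta^2.\tag{3.9}$$
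By (2.2), the second estimate follows from the first.

Let $\Gamma\subset\widetilde W$ be the preimage under $y$ of a general hyperplane. It is irreducible by Bertini's theorem [Jo, Théorème 6.3], because the image of $y$ is a surface.

Moreover, $\Gamma$ is reduced and $dx|_\Gamma\ne0$. To see this, note that at a general point of $W$ the map $(dx,dy)$ is injective, and neither $dx$ nor $dy$ is zero. So some hyperplane section through that point is smooth there, with tangent line not killed by $dx$. This is an open condition on the irreducible variety of incident point–hyperplane pairs. Hence it holds at some point of a general $\Gamma$.

Replace $\Gamma$ by its normalization, and let $g$ be its genus.

*The genus bounds $\mathsf R\cdot\mathsf B$.* Let $z$ be a separating element of $k(\Gamma)$. The coefficients of $y'$ are $q_0$-th powers, so $y'$ annihilates $\partial_z^{(j)}\phi$ for $0\le j\le e^2$.

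Suppose that $y''\in V\otimes k(\Gamma)$ also annihilates these vectors. Since $dx\ne0$, the Taylor expansion of $x$ gives a subscheme of length $e^2+1$ common to the curves $y'$ and $y''$. By Bézout's theorem and the irreducibility of $y'$, the polynomial $y''$ is proportional to $y'$. So the vectors span exactly the hyperplane annihilated by $y'$.

Choose the lexicographically least $j_1<\dots<j_{M-1}\le e^2$ for which these vectors are independent. Then $\bigwedge_i\partial_z^{(j_i)}\phi$, viewed as an element of $V\otimes k(\Gamma)$, is proportional to $y'$.

By minimality, replacing $z$ by $z'$ and $\phi$ by $h\phi$ multiplies this wedge product by $(dz/dz')^{\sum j_i}h^{M-1}$, as in [SV, §1]. Its coordinates are therefore regular sections of a line bundle of degree $(2g-2)\sum j_i+(M-1)e\,\mathsf A\cdot\mathsf B$. Thus
$$\mathsf R\cdot\mathsf B\lesssim g+\delta.$$

*Conversely, $\mathsf R\cdot\mathsf B$ bounds the genus.* Start with the field generated by a nonconstant coordinate of $y$, and build $k(\Gamma)$ in three stages.

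1. Adjoin the other coordinates of $y$. The relative degrees are $O(1)$, and these functions have degree at most $\mathsf B^2\le\delta$.
2. Adjoin the $q_0$-th roots of the coordinates of $y'$. The relative degrees are at most $\mathsf B^2\lesssim r$, and these functions have degree at most $\mathsf R\cdot\mathsf B/q_0$.
3. Adjoin $s$ and $w$. The relative degrees are at most $e^2$, because $x$ lies on the distinct irreducible curves $y$ and $y'$. These functions have degree at most $\mathsf A\cdot\mathsf B\le\delta$.

By (2.1), $g\lesssim\delta+(r/q_0)\,\mathsf R\cdot\mathsf B$. Combining the two bounds with (3.6) gives
$$\mathsf R\cdot\mathsf B\lesssim\delta+\eta^2\,\mathsf R\cdot\mathsf B.$$
This proves (3.9) when $\eta$ is small.

### Step 5. A Frobenius correspondence

By (3.5) and (3.6),
$$\delta^2/q_0\lesssim\eta^2|\mathcal C_1|.\tag{3.10}$$

First, $y'$ takes values in $Y$. Let $h$ be a polynomial of bounded degree vanishing on $Y$; such polynomials cut out $Y$. The function $h(y')$ is a $q_0$-th power, and by (3.7) it vanishes on every $v_\gamma$. If it were nonzero, (3.3) and (3.9) would give $q_0|\mathcal C_1|\lesssim\mathsf A\cdot\mathsf R\lesssim\delta^2$. This contradicts (3.10).

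From now on, powers and roots of vectors are taken coordinatewise. Let $q_1=p^i$, with $i\in\mathbb Z$, be maximal such that
$$\psi=(y')^{1/q_1}$$
is separable over $k(y)$. This maximum exists because $y'$ is algebraic over $k(y)$ and nonconstant. Put $L_1=k(y,\psi)$.

The coordinates of $\psi$ are both separable and purely inseparable over $L$, so $L_1\subset L$. Put $l=[L:L_1]$. By maximality, some coordinate $\psi_{i_0}$ is not a $p$-th power in $L_1$. If $q_1<q_0$, then $L$ contains the $(q_0/q_1)$-th root of $\psi_{i_0}$, which has degree $q_0/q_1$ over $L_1$. So in every case
$$q_1l\ge q_0.\tag{3.11}$$
Since $l\le er$, we have $q_1>1$.

As $\widetilde W$ is normal, $[\psi]$ is a morphism, with class $\mathsf R/q_1$. It is nonconstant and $\mathsf B^2>0$, so $\mathsf R\cdot\mathsf B/q_1\ge1$ by the Hodge index theorem. Hence
$$q_1\lesssim\delta\lesssim m/\mu.\tag{3.12}$$

Let $\Sigma\subset Y\times Y^{1/q_1}$ be the closure of the image of $(y,\psi)$. It has function field $L_1$. By (3.7), it contains $(\gamma,\gamma^{1/q_1})$ for every $\gamma\in\mathcal C_1$. We show that $\Sigma$ is étale over $Y$ at most of these points.

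Let $H_i(X,t,u)$ be the irreducible polynomial with $H_i(\psi_i,t,u)=0$. The map $(\psi_i,t,u)$ has degree at least $l$ onto the surface $H_i=0$. So the projection formula gives
$$\deg_XH_i\le\frac{\mathsf B^2}l,\qquad\deg_{t,u}H_i\le\frac{\mathsf R\cdot\mathsf B}{q_1l}.$$
Evaluate a first partial derivative of $H_i$ at $(\psi_i,t,u)$. If the result is nonzero, then by (3.3), (3.9) and (3.11), the number of branches $v_\gamma$ on which it vanishes is at most
$$\frac{(\mathsf B^2)(\mathsf A\cdot\mathsf R)+(\mathsf R\cdot\mathsf B)(\mathsf A\cdot\mathsf B)}{q_1l}\lesssim\frac{\delta^2}{q_0}.$$

All the functions $\partial_XH_i$ are nonzero, because $L_1/k(t,u)$ is separable. One of $\partial_tH_{i_0}$ and $\partial_uH_{i_0}$ is nonzero, because $d\psi_{i_0}\ne0$ in $\Omega_{L_1/k}$. Remove the members at which any of these $M+1$ functions vanishes. By (3.10), a set $\mathcal C_2$ of at least $|\mathcal C_1|/2$ members remains.

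Let $\gamma\in\mathcal C_2$. The equations $H_i=0$, for $1\le i\le M$, define a subscheme of $Y\times V$ that is étale over $Y$ at $(\gamma,\gamma^{1/q_1})$. It contains the surface $\Sigma$, so the two agree near that point. The tangent plane of $\Sigma$ there is therefore the graph of a **nonzero** linear map
$$\lambda_\gamma:T_\gamma Y\to(T_\gamma Y)^{1/q_1}.$$

### Step 6. The subline

For $x\in P$, consider the two equations
$$y(x)=0,\qquad\psi(x^{1/q_1})=0\tag{3.13}$$
on $\Sigma$. Each is a hyperplane condition in one factor. So the number of isolated solutions is at most the corresponding intersection number, which is $\mathsf R\cdot\mathsf B/(q_1l)\lesssim\delta/q_0$.

If $\gamma\in\mathcal C_2$ and $x\in P_\gamma$, then $(\gamma,\gamma^{1/q_1})$ solves (3.13). It is a transversal solution for only $O(m\delta/q_0)$ pairs $(x,\gamma)$. By (3.5), some $\gamma\in\mathcal C_2$ belongs to only
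$$O\big(mr/(Dq_0)\big)=O(\eta^2\mu)$$
such pairs. Fix this $\gamma$. At least $\mu/2$ points $x\in P_\gamma$ give non-transversal solutions.

Choose a basis $\alpha,\beta$ of $T_\gamma Y$ and put $z(x)=(\alpha(x),\beta(x))$. This vector is nonzero for $x\in P_\gamma$, since $\Delta(x,\gamma)\neq0$. In this basis, the differentials of the two equations (3.13) are
$$z(x)\qquad\text{and}\qquad\big((\lambda_\gamma\alpha)(x^{1/q_1}),\ (\lambda_\gamma\beta)(x^{1/q_1})\big).$$
The $q_1$-th power of the second vector equals $\Lambda z(x)$, for a nonzero $2\times2$ matrix $\Lambda$ that does not depend on $x$. So non-transversality means that
$$z(x)^{q_1}\wedge\Lambda z(x)=0.\tag{3.14}$$

By (3.1), the map $\varphi(x)=[z(x)]$ is at most $e^2$-to-one. So it takes at least three values on our $\mu/2$ points. Choose the basis so that three of these values are $0,1,\infty$.

By (3.14), the vectors $(1,0)$, $(0,1)$ and $(1,1)$ are then eigenvectors of $\Lambda$. Thus $\Lambda$ is a nonzero scalar, and (3.14) says exactly that
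$$\varphi(x)\in\mathbb P^1(\mathbb F_{q_1}).$$

It remains to descend to $K$. The span of $\gamma,\alpha,\beta$ corresponds to the projective tangent plane of $\bar Y$ at $\gamma$, so it is invariant under every $\sigma\in\operatorname{Aut}(k/K)$. Hence $\varphi^\sigma=g_\sigma\circ\varphi$ on $\gamma$ for a Möbius transformation $g_\sigma$. The values $0,1,\infty$ are attained at points of $K^2$, so $g_\sigma$ is the identity.

The values of $\varphi$ at our $\mu/2$ points are therefore fixed by $\operatorname{Aut}(k/K)$. They are also separable over $K$, so they lie in $\mathbb P^1(\mathbb F_q)$, where $\mathbb F_q=\mathbb F_{q_1}\cap K$. Finally, $q+1\ge\mu/(2e^2)$, and $q\le q_1\lesssim m/\mu$ by (3.12). So $\gamma$ satisfies $(*)$. ∎

## 4. Proofs of Theorem 5 and Corollary 6

*Proof of Theorem 5.* We may take $m$ to be the actual number of points. Put $\mu_0=I/(2n)$. The curves with fewer than $\mu_0$ points contribute at most $I/2$ incidences. By Lemma 8(a), those with at least $2d\sqrt m$ points contribute at most $2m$.

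Apply Theorem 4 for each $\mu=2^j\mu_0<2d\sqrt m$, $j\geq0$. If some curve satisfies $(*)$ for one of these values, we have the required subfield and subline. Otherwise there are $O(m^2\mu^{-5/2})$ curves with between $\mu$ and $2\mu$ points. Summing gives
$$I\lesssim m+m^2(n/I)^{3/2}.$$
Hence $I\lesssim m+m^{4/5}n^{3/5}$, which contradicts the hypothesis when $C$ is large. ∎

*Proof of Corollary 6.* We use the dual of Elekes's configuration [E]. Take the points $(1/a,b)$ with $a,b\in A$ and $a\ne0$. Take the $S$ lines $\pi X_1+X_2=\sigma$ with $\pi\in AA$ and $\sigma\in A+A$.

The point $(1/a,b)$ lies on the line $(\pi,\sigma)=(aa',b+a')$ for every $a'\in A$. So $I\ge N^2(N-1)$, and Theorem 5 applies with $m=N^2$ and $n=S$ when $c$ is small. The conclusion follows because $a=1/X_1$ is a projective coordinate on each line. ∎

## 5. Proofs of the expansion theorems

The reduction to incidences follows the standard route of [ES, H]. We give it in a form valid in every characteristic. We use Hrushovski's group configuration theorem, which holds in all characteristics; see [EH, §2], and [BB, §3] for its use in this context.

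**Group configuration theorem.** *Let $x,y,z,x',y',c$ be pairwise algebraically independent over $k$, with total transcendence degree $3$. Suppose that the triples*
$$(x,y,z),\quad(x',y',z),\quad(x,x',c),\quad(y,y',c)$$
*are algebraically dependent. Then, over an algebraically closed extension of $k$ independent of these elements, $x,y,z$ are interalgebraic with elements $g,h,g+h$ of a connected one-dimensional algebraic group.*

**Proposition 9.** *Let $F$ be as in Theorem 3. Let $A_1,A_2,A_3\subset K$ be finite and nonempty, with $a=|A_1|\le b=|A_2|$. Let $Z$ count the zeros of $F$ in $A_1\times A_2\times A_3$ that lie on no axis-parallel line contained in $\{F=0\}$. Put $\mathcal E=Z^2/|A_3|$.*

*If $\mathcal E\ge C(a^{8/5}b^{6/5}+b^2)$, then there is a subfield $\mathbb F_q\subseteq K$ with $q\lesssim a^2b^2/\mathcal E$, and a copy of $\mathbb F_q$ of bounded degree contains $\gtrsim\mathcal E/b^2$ elements of $A_1$.*

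*Proof.* By Cauchy–Schwarz, there are at least $\mathcal E$ pairs of counted zeros $(x,y,z)$, $(x',y',z)$ with the same last coordinate. In a counted zero, any two coordinates determine the third up to $d$ choices.

These pairs lie on the variety $F(x,y,z)=F(x',y',z)=0$ in $k^5$. Its components have dimension at least $3$, and its fibres over $z$ have dimension at most $2$. So each of its $O(1)$ components has dimension $3$ and dominates the $z$-line. Choose a component containing $\gtrsim\mathcal E$ of the pairs.

At the generic point of this component, $(x,y,z)$ and $(x',y',z)$ are generic zeros of $F$ and are independent over $z$. The projection forgetting $z$ has as its closure an irreducible hypersurface $\rho(x,x',y,y')=0$ of bounded degree.

The irreducible factors of $\rho(\cdot,\cdot,y,y')$ over $\overline{k(y,y')}$ are conjugate. Let $h$ be one that vanishes at $(x,x')$. We claim that the field generated by the ratios of its coefficients has transcendence degree $2$ over $k$.

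The degree is not $0$, because $x,x'$ are independent. Suppose it is $1$, and let $c$ be a transcendental element of that field. Then $(x,x',c)$ and $(y,y',c)$ are dependent. The element $c$ is independent of each of $x,x',z$, since each of these is transcendental over $k(y,y')$. It is independent of $y$ because $x,x',y$ are independent, and similarly of $y'$. The group configuration theorem now makes $F$ group-like. This proves the claim.

Consider the constructible set $\mathcal H$ of triples $(y,y',h)$ such that $\rho(\cdot,\cdot,y,y')$ is nonzero and $h$ is one of its irreducible factors, up to scalars. It has bounded complexity and finite fibres over the $(y,y')$-plane. So the curves $h$ form a two-parameter family of bounded complexity.

By the claim, the union of the infinite fibres of $(y,y',h)\mapsto h$ has dimension at most $1$. Its projection to the $(y,y')$-plane lies on a curve of bounded degree. Enlarge this curve to contain the parameters at which $\rho$ vanishes identically. It contains $O(b)$ points of $A_2^2$, which account for $O(ab)$ of our pairs.

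Away from this curve, each $h$ arises from $O(1)$ parameters. We therefore have $O(b^2)$ distinct curves with $\gtrsim\mathcal E$ incidences with $A_1^2$. Theorem 5 gives a subfield with $q\lesssim a^2b^2/\mathcal E$, and a curve $\gamma$ with $\gtrsim\mathcal E/b^2$ points of $A_1^2$ on an $\mathbb F_q$-subline, defined by a function $\alpha/\beta$.

One of the two coordinates is nonconstant on $\gamma$, hence $O(1)$-to-one. The irreducible relation between this coordinate and $\alpha/\beta$ on $\gamma$ has bounded degree, and it defines the required copy of $\mathbb F_q$. ∎

*Proof of Theorem 3.* As $F$ is irreducible and involves every variable, its zero set contains $O(1)$ axis-parallel lines. These carry $O(N)$ zeros. So $\mathcal E\gtrsim N^3/\lambda^2$, and Proposition 9 applies. ∎

**Lemma 10.** *If $f\in k[x,y]$ involves both variables and $z-f(x,y)$ is group-like, then $f$ is special.*

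*Proof.* By the Nullstellensatz, we may enlarge $k$ to the field in the definition of group-like. We then have nonconstant $g\in G(\overline{k(x)})$ and $h\in G(\overline{k(y)})$ with $g+h$ algebraic over $k(f)$.

Let $\sigma$ be an automorphism of $\overline{k(x)}$ over $k(x)$, and extend it so that it fixes $\overline{k(y)}$. It fixes $f$, so $\sigma g+h$ is algebraic over $k(f)$. Thus $\sigma g-g$ is algebraic over both $k(f)$ and $k(x)$, and so lies in $G(k)$. It is a torsion element, since $g$ has finitely many conjugates.

These constants and their analogues for $h$ generate a finite subgroup of $G$. After taking the quotient and applying a power of Frobenius if necessary, we have $g\in G(k(x))$ and $h\in G(k(y))$. So $G$ is a rational curve, that is, $\mathbb G_a$ or $\mathbb G_m$. Hence a rational function $\omega$ of the form $g(x)+h(y)$ or $g(x)h(y)$ is algebraic over $k(f)$.

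The generalized Lüroth theorem [Sc, §1.2] says that a subfield of $k(x,y)$ of transcendence degree $1$ over $k$ that contains a nonconstant polynomial is generated by a polynomial. Let $f_0$ be a polynomial generating the algebraic closure of $k(f)$ in $k(x,y)$. Then $f=Q(f_0)$ with $Q$ a polynomial, and $\omega=R(f_0)$ with $R$ rational.

The poles of $\omega$ in the affine plane lie on axis-parallel lines. In the multiplicative case its zeros do too. Suppose that $c\in k$ is a pole of $R$, or, in the multiplicative case, a zero or pole of $R$. Then $f_0-c$ vanishes only on such lines, so $f_0-c=F(x)G(y)$ and we are done.

In the remaining case, $R(f_0)=g(x)+h(y)$ with $R,g,h$ polynomials. For each $y_0\in k$, the field $k(f_0(x,y_0))$ lies between $k(g)$ and $k(x)$. A simple finite extension has only finitely many intermediate fields. So infinitely many $y_0$ give the same field $k(F)$, with $F$ a polynomial.

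Two polynomial generators of this field differ by an affine map. It follows that $f_0=a(y)F(x)+G(y)$ for polynomials $a,G$. Comparing leading coefficients in $x$ in $R(f_0)=g(x)+h(y)$ shows that $a$ is constant. ∎

*Remark.* If $K$ is perfect and $f\in K[x,y]$ is special, then $Q,F,G$ can be chosen over $K$, so our definition agrees with Tao's. Indeed, normalize $f_0$ to have constant term $0$ and leading coefficient $1$. It is then Galois invariant, and so is $Q$. A decomposition $f_0=F(x)+G(y)$ or $f_0=c+F(x)G(y)$ can be read off rationally from the coefficients of $f_0$.

*Proof of Theorem 1.* A non-special $f$ involves both variables. By Lemma 10, $F=z-f(x,y)$ is not group-like. Put $a=|A|$ and $b=|B|$, and suppose that $S<C^{-1}a^{2/5}b^{4/5}$. Since $b\le a^2$, we also have $S<a^2/C$, so $a$ is large.

Take $A_1=A$, $A_2=B$ and $A_3=f(A,B)$. The axis-parallel lines in $\{F=0\}$ carry $O(b)$ of the $ab$ zeros. So $\mathcal E\gtrsim a^2b^2/S$, and the two upper bounds on $S$ give the hypothesis of Proposition 9. Its conclusion is alternative 2. ∎

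*Proof of Corollary 2.* Alternative 2 implies $|A|^2/S\lesssim q\lesssim S$. If $\mathbb F_q=K$, this gives $S\gtrsim|K|$. Otherwise it gives $S\gtrsim|A|^2/q_*$. This proves (a).

For (b), assume $|A|\le|B|$ and take $q_*=|K|^{1/2}$. Either hypothesis gives $|A|\ge|K|^{3/4}$ and $|A||B|\ge|K|^{5/3}$. Hence $|B|\le|A|^2$, and both $|A|^2/q_*$ and $|A|^{2/5}|B|^{4/5}$ are at least $|K|$. ∎
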